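# Cutoff for Kawasaki dynamics via linearization in the moderate deviation regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove total variation cutoff for the Kawasaki dynamics of a strongly mixing lattice gas in a cube of side $N$, in every dimension $d$ and without a gradient condition. The mixing time is $(1+o(1))\,dN^2\log N/(2a_1)$, where $a_1$ is the first positive Neumann eigenvalue of the linearized hydrodynamic operator. The chain spends almost all of this time at a moderate distance from equilibrium. There its evolution is linear to leading order, and a logarithmic Sobolev inequality holds with the constant of the linearized dynamics. The result covers the ferromagnetic Ising model at every temperature above the critical one.

## 1. Introduction

The subject of this paper is the convergence to equilibrium of Kawasaki dynamics, the Markov chain with generator

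$$L_Ng(\eta)=\sum_{b\subset\Lambda_N}c_b(\eta)\big[g(\eta^b)-g(\eta)\big],\qquad \Lambda_N=\{1,\dots,N\}^d. \tag{1.1}$$

Here $\eta\in\{0,1\}^{\Lambda_N}$ is a particle configuration, $b$ is a nearest-neighbor bond, and $\eta^b$ results from exchanging the two occupation variables on $b$. The rates are local and reversible for a finite-range Gibbs measure (see Section 2). The number of particles is conserved, and we take it to be $(\rho+o(1))N^d$ with $0<\rho<1$.

The chain (1.1) is the standard model of diffusion in an interacting gas, and the standard local sampler for the Ising model at fixed magnetization. Let $T_N(\theta)$ be the first time at which its worst-case total variation distance from equilibrium is at most $\theta$. The chain has *cutoff* if $T_N(\theta)/T_N(\theta')\to1$ for all $\theta,\theta'\in(0,1)$. Under strong spatial mixing the relaxation time is of order $N^2$ [18], and so is the logarithmic Sobolev constant [25, 3]. This gives $T_N=O(N^2\log N)$, but it does not decide whether there is cutoff.

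For the non-conservative Glauber dynamics, Lubetzky and Sly [19] proved cutoff under strong spatial mixing. Their argument uses the fact that information travels only a polylogarithmic distance before mixing, which is false for (1.1). Among diffusive conservative systems, the closest results concern the simple exclusion process, which has no interaction besides exclusion. Wilson [24] found the sharp lower bound on a segment and Lacoin [16] the matching upper bound. See [6] for higher dimensions, [13, 21] for systems with reservoirs, and [4] for one-dimensional convex interfaces. These works use explicit eigenfunctions, monotonicity, duality or negative dependence.

None of these tools is available for a general lattice gas. The model is *non-gradient*, and its diffusion matrix $D$ is known only through a variational formula [23]. The quantitative hydrodynamic limit of [10] has a small exponent, and the non-equilibrium fluctuation theorem of [17] concerns gradient models in $d\le3$. Both work on times of order $N^2$, while mixing takes longer by a factor $\log N$.

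We use an idea of Gasteratos, Salins and Spiliopoulos [11], who, building on [22], designed importance sampling schemes for small-noise reaction-diffusion equations. They work between the central limit and large deviation scales. There the dynamics near a stable equilibrium can be replaced by its linearization, and a quadratic functional of finitely many leading eigenvectors controls the problem. In (1.1) the noise intensity is $N^{-d}$. Measured in units of the equilibrium fluctuations, a density perturbation has to decay from $N^{d/2}$ to $1$. The leading term of the mixing time is therefore the time needed to cross the moderate deviation window.

Our main contribution is the asymptotic formula

$$T_N(\theta)=(1+o(1))\,\frac{d\,N^2\log N}{2a_1},\qquad 0<\theta<1, \tag{1.2}$$

where $a_1$ is the first positive Neumann eigenvalue of $-\nabla\cdot D\nabla$ on the unit cube. As far as we know, cutoff for the Ising Kawasaki dynamics on a lattice was open at every nonzero interaction strength, even for $d=1$. The proof needs no rate of homogenization. What it needs is that every error be small compared with the Dirichlet form of the current law, up to an additive $O(\log N)$. Errors that are merely small compared with the volume would not suffice.

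Section 2 contains the hypotheses and the two substantial theorems that we quote. In Section 3 we state the main results and prove the estimates in the moderate deviation regime. Section 4 derives (1.2) from them, Section 5 treats the Ising model, and Section 6 lists what remains open. Auxiliary lemmas are proved in Appendix A.

## 2. Notation and Assumptions

Distances in $\mathbb Z^d$ are measured in the supremum norm, $e_1,\dots,e_d$ are the unit vectors, and $B_k=\{-k,\dots,k\}^d$. For a function $g$ on $\{0,1\}^{\mathbb Z^d}$ we set $\nabla_bg(\eta)=g(\eta^b)-g(\eta)$ and $\tau_xg(\eta)=g(\eta_{x+\cdot})$. We call $g$ *local* if it depends on finitely many sites. The number of particles in $\Lambda$ is $\mathcal N_\Lambda$. Constants $C,c>0$ may depend on the model and on parameters already fixed, but never on $N$. Statements involving $N$ are meant for all large $N$.

**Hypothesis 1(a).** The interaction is a translation invariant family of real numbers $J_A$, indexed by the finite sets $A\subset\mathbb Z^d$. For some integer $r\ge1$, $J_A=0$ whenever $\operatorname{diam}A>r$.

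Put $H_\Lambda(\eta)=\sum_{A\cap\Lambda\neq\emptyset}J_A\prod_{x\in A}\eta_x$. For a finite set $\Lambda$, a boundary condition $\sigma$ and a field $h\in\mathbb R^\Lambda$, let

$$\mu^\sigma_{\Lambda,h}(\eta)\propto\exp\Big(-H_\Lambda(\eta)+\sum_{x\in\Lambda}h_x\eta_x\Big)$$

on configurations equal to $\sigma$ outside $\Lambda$.

**Hypothesis 1(b).** There are $C,c>0$ with the following property. For all finite $\Delta\subset\Lambda$, all $h$, and all $\sigma,\sigma'$ differing only at one site $y\notin\Lambda$, the marginals of $\mu^\sigma_{\Lambda,h}$ and $\mu^{\sigma'}_{\Lambda,h}$ on $\Delta$ are within total variation distance $C|\Delta|e^{-c\operatorname{dist}(y,\Delta)}$.

This is the Dobrushin–Shlosman condition [9], uniformly in the field. From now on $h$ is constant, and $\nu^\sigma_{\Lambda,n}$ denotes $\mu^\sigma_{\Lambda,h}$ conditioned on $\mathcal N_\Lambda=n$.

We use the standard consequences of this condition. There is a unique infinite-volume Gibbs measure $\mu_h$, it is translation invariant, and its correlations decay exponentially. Finite-volume expectations of a local function approach their $\mu_h$ values exponentially fast in the distance to the boundary, uniformly in $\sigma$ and $h$. On growing cubes $B$, the mean and variance of $\mathcal N_B$, divided by $|B|$, converge uniformly to the continuous functions $\mu_h(\eta_0)$ and $\chi(h)=\sum_x\operatorname{Cov}_{\mu_h}(\eta_0,\eta_x)>0$.

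**Lemma 2.1.** *The following hold for $\pi=\mu^\sigma_{\Lambda,h}$, uniformly in $\Lambda,\sigma,h$.*

1. *$c\,e^{-|h|}|\Lambda|\le\operatorname{Var}_\pi\mathcal N_\Lambda\le Ce^{-|h|}|\Lambda|$.*
2. *If $\Delta,\Delta'\subset\Lambda$ are at distance $k>r$, then $\pi(\eta_\Delta,\eta_{\Delta'})\le\exp(C|\Delta||\Delta'|e^{-ck})\,\pi(\eta_\Delta)\pi(\eta_{\Delta'})$.*
3. *For local $g$ and finitely many real weights $w_x$, $\ \log\pi\big(\exp\sum_xw_x[\tau_xg-\pi(\tau_xg)]\big)\le C_g\sum_xw_x^2$.*
4. *If $n=\pi(\mathcal N_\Lambda)$ is an integer, then $\pi(\mathcal N_\Lambda=n)\ge c|\Lambda|^{-1/2}$.*

The proof is in Appendix A.1. We turn to the dynamics.

**Hypothesis 2.** The rates $c_b$ are strictly positive and translation covariant, and depend only on sites within distance $r$ of $b$. They satisfy $c_b(\eta)e^{-H_b(\eta)}=c_b(\eta^b)e^{-H_b(\eta^b)}$.

**Hypothesis 3.** The boundary conditions $\sigma_N$ are arbitrary, and the particle numbers satisfy $n_N/N^d\to\rho\in(0,1)$.

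Let $\Omega_N$ be the resulting state space and $\nu=\nu^{\sigma_N}_{\Lambda_N,n_N}$. Let $\mu=\mu^{\sigma_N}_{\Lambda_N,h_N}$, with $h_N$ chosen so that $\mu(\mathcal N_{\Lambda_N})=n_N$. By Lemma 2.1(4),

$$\nu\le CN^{d/2}\mu. \tag{2.1}$$

The fields $h_N$ converge to the field $h_\rho$ of density $\rho$. We write $\mu_\infty=\mu_{h_\rho}$ and $\chi=\chi(h_\rho)$. The next lemma is proved in Appendix A.2.

**Lemma 2.2.** *For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for all large cubes $B$. If $\pi=\mu^\sigma_{B,h}$ with $|h-h_\rho|\le\delta$, and $n$ is an integer with $|n-\rho|B||\le\delta|B|$, then*

$$-\log\pi(\mathcal N_B=n)\le(1+\varepsilon)\frac{(n-\pi(\mathcal N_B))^2}{2\chi|B|}+\log|B|.$$

We speed up time, so that $\eta(t)$ has generator $N^2L_N$. A *density* is a function $f\ge0$ with $\nu(f)=1$. The law of the process started from $f\nu$ is $\mathbb P_f$, and $\|\cdot\|_q$ is the norm of $L^q(\nu)$. We set

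$$\operatorname{Ent}f=\nu(f\log f),\qquad I(f)=\frac{N^2}2\sum_{b\subset\Lambda_N}\nu\big(c_b(\nabla_b\sqrt f)^2\big),\qquad \bar I(f)=I(f)+\log N.$$

**Theorem 2.1** (Yau [25]; Cancrini, Martinelli and Roberto [3]). *For every cube $B$ of side $k$, every $\pi=\nu^\sigma_{B,n}$ and every $f\ge0$ with $\pi(f)=1$,*

$$\pi(f\log f)\le Ck^2\sum_{b\subset B}\pi\big(c_b(\nabla_b\sqrt f)^2\big),$$

*with $C$ independent of $k,\sigma,n$. In particular $\operatorname{Ent}f\le CI(f)$.*

A *form* is a family of functions $\omega=(\omega_b)$ with $\omega_b(\eta^b)=-\omega_b(\eta)$. When the sums converge, we define the functions

$$\operatorname{div}\omega=\sum_bc_b\omega_b,\qquad(\omega,\omega')=\frac12\sum_bc_b\omega_b\omega'_b,\qquad|\omega|^2=(\omega,\omega).$$

On $\Lambda_N$ we have $L_Ng=\operatorname{div}\nabla g$. For $\pi=\nu$ or $\pi=\mu_\infty$, reversibility gives

$$\pi(g\operatorname{div}\omega)=-\pi\big((\nabla g,\omega)\big). \tag{2.2}$$

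Writing $\nabla_bf=(\nabla_b\sqrt f)(\sqrt{f(\eta)}+\sqrt{f(\eta^b)})$ and using Cauchy–Schwarz and reversibility, we obtain

$$|\nu(fN^2\operatorname{div}\omega)|\le2\,I(f)^{1/2}\,\nu(fN^2|\omega|^2)^{1/2}. \tag{2.3}$$

Let $\mathcal H$ be the Hilbert space of forms on $\mathbb Z^d$ with $\omega_b\in L^2(\mu_\infty)$ and $\omega_{b+x}=\tau_x\omega_b$. Its inner product is

$$\langle\omega,\omega'\rangle_{\mathcal H}=\frac12\sum_{i=1}^d\mu_\infty\big(c_{\{0,e_i\}}\,\omega_{\{0,e_i\}}\,\omega'_{\{0,e_i\}}\big).$$

It contains the gradients of formal sums $\alpha^p=\nabla\sum_x(p\cdot x)\eta_x$, $p\in\mathbb R^d$, and $\nabla\Gamma_F=\nabla\sum_x\tau_xF$, $F$ local. Let $\mathcal H_0$ be the closure of the forms $\nabla\Gamma_F$. A form is *closed* if, almost surely, its sum along every finite closed path of exchanges vanishes.

**Theorem 2.2** (Varadhan and Yau [23]). *Every closed form in $\mathcal H$ belongs to $\alpha^p+\mathcal H_0$ for some $p\in\mathbb R^d$.*

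Let $\omega^p$ be the orthogonal projection of $\alpha^p$ onto $\mathcal H_0^\perp$. The Green–Kubo diffusion matrix is the symmetric matrix $D$ given by

$$\chi\;p\cdot Dp=\|\omega^p\|_{\mathcal H}^2=\inf_{F\text{ local}}\|\alpha^p+\nabla\Gamma_F\|^2_{\mathcal H}. \tag{2.4}$$

It is positive definite; this also follows from (3.3) below.

Let $\mathcal A$ be the self-adjoint operator in $L^2=L^2((0,1)^d)$ associated with the quadratic form $\int\nabla u\cdot D\nabla u$ on $H^1$. The equation $\partial_tu=-\mathcal Au$ is the hydrodynamic equation linearized at $\rho$. We denote the eigenvalues of $\mathcal A$ by $0=a_0<a_1\le a_2\le\cdots$, and orthonormal eigenfunctions by $\varphi_0=1,\varphi_1,\varphi_2,\dots$. Each $\varphi_k$ is bounded.

## 3. Moderate Deviations, Slow Modes and Asymptotic Theory

### 3.1. Setting and main results

For $u\in L^2$ and $x\in\Lambda_N$, let $u_x$ be the average of $u$ over $N^{-1}(x+[-1,0]^d)$. The fluctuation field and its first $k_0$ modes are

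$$Y(u)=(\chi N^d)^{-1/2}\sum_{x\in\Lambda_N}u_x\big(\eta_x-\mu(\eta_x)\big),\qquad\mathbf Y=\big(Y(\varphi_1),\dots,Y(\varphi_{k_0})\big).$$

On $\Omega_N$ we have $Y(\varphi_0)=0$. We write $|\mathbf Y|$ for the Euclidean norm, which is zero if $k_0=0$.

**Definition 3.1.** A sequence of sets $\mathcal G\subset\Omega_N$ is *typical* if $\nu(\mathcal G^c)\le e^{-cN^d}$ for some $c>0$. A sequence of functions $X$ is *$\varepsilon$-small* if $\nu(e^{X^2/\varepsilon})\le N^d$.

By convexity, a sum of two $\varepsilon$-small functions is $4\varepsilon$-small. If $\log\mu(e^{\theta X})\le v\theta^2$ for all $\theta$, then $\mu(e^{X^2/8v})\le\sqrt2$, so $X$ is $8v$-small by (2.1). In particular, Lemma 2.1(3) shows that

$$Y(u)\text{ is }C\|u\|_{L^2}^2\text{-small, even if }u\text{ depends on }N. \tag{3.1}$$

If $X$ is $\varepsilon$-small, then Markov's inequality, the entropy inequality and Theorem 2.1 give

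$$\nu(|X|>z)\le N^de^{-z^2/\varepsilon},\qquad\nu(fX^2)\le C_*\varepsilon\,\bar I(f) \tag{3.2}$$

for every density $f$. The constant $C_*$ depends only on the model.

Hypotheses 1–3 are in force from here on. Let $f^\xi_t$ be the density of $\eta(t)$ when $\eta(0)=\xi$.

**Theorem 3.1** (Cutoff). *Let $t_N=d\log N/(2a_1)$. For every $\varepsilon\in(0,1)$,*

$$\lim_{N\to\infty}\max_{\xi\in\Omega_N}\big\|f^\xi_{(1+\varepsilon)t_N}-1\big\|_2=0,\qquad\lim_{N\to\infty}\max_{\xi\in\Omega_N}\tfrac12\big\|f^\xi_{(1-\varepsilon)t_N}-1\big\|_1=1.$$

*Hence (1.2) holds, and cutoff occurs at the same time in total variation, in relative entropy and in $L^2$.*

The theorem rests on two estimates in the moderate deviation regime.

**Theorem 3.2** (Sharp logarithmic Sobolev inequality). *Let $k_0\ge0$ and $0<a<a_{k_0+1}$. There are a typical set $\mathcal G$ and a constant $C$ such that every density $f$ supported in $\mathcal G$ satisfies*

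$$\operatorname{Ent}f\le\frac2a\,I(f)+\nu\big(f|\mathbf Y|^2\big)+C\log N.$$

**Theorem 3.3** (Linearization). *Let $k_0$ be the multiplicity of $a_1$, and let $s,\gamma,A>0$. There is $\delta>0$ such that, whenever $\log N\le R\le\delta N^{d/2}$, $f\ge0$, $\nu(f)\le1$ and $\|f\|_2\le e^{AR^2}$,*

$$\mathbb P_f\Big(\sup_{t\le s}\big|\mathbf Y(\eta(t))-e^{-a_1t}\,\mathbf Y(\eta(0))\big|>\gamma R\Big)\le e^{-\delta R^2}.$$

**Remark 1.** Theorem 3.2 with $k_0=0$ gives the upper bound on the mixing time. For the lower bound we apply Theorem 3.3 on order $\log N$ consecutive intervals, so its assumption on $\|f\|_2$ has to be propagated. This is done with Theorem 3.2 and the gap $a_1<a_{k_0+1}$, which plays the part of the spectral gap condition in [11].

### 3.2. On forms that realize the linearized dynamics

We first write $\eta_0-\eta_{e_i}$ exactly as a divergence. The telescoping over canonical expectations used for this follows the integration by parts method of [23]. We need it to converge in the supremum norm.

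**Lemma 3.1.** *Uniformly in $\sigma$ and $n$, $\ |\nu^\sigma_{B_k,n}(\eta_0-\eta_{e_i})|\le Ce^{-ck}$.*

*Proof.* We may assume that $k$ is large and $0<n<|B_k|$. Write $g=\eta_0-\eta_{e_i}$, $\mathcal N=\mathcal N_{B_k}$ and $\pi_h=\mu^\sigma_{B_k,h}$. Choose $h$ with $\pi_h(\mathcal N)=n$ and put $v=e^{-|h|}|B_k|$. Consider the entire function

$$\phi(z)=\pi_h\big(g\,e^{z(\mathcal N-n)}\big).$$

By Lemma 2.1(1), $\pi_h(e^{x(\mathcal N-n)})\le e^{C_1vx^2}$ for real $|x|\le2\pi$. Let $\varrho=\min\{2\pi,(\theta k/v)^{1/2}\}$, with $\theta>0$ to be chosen. Then $|\phi|\le e^{C_1\theta k}$ on the disc $|z|\le\varrho$.

For real $x$ we have $\phi(x)=\pi_{h+x}(g)\,\pi_h(e^{x(\mathcal N-n)})$. Since $\mu_{h+x}(g)=0$, mixing gives $|\pi_{h+x}(g)|\le Ce^{-c_1k}$. Thus $|\phi|\le Ce^{(C_1\theta-c_1)k}$ on the real diameter of the disc.

In either half-disc, the diameter has harmonic measure at least $1/3$ from each point $\mathrm it$ with $|t|\le\varrho/2$. Since $\log|\phi|$ is subharmonic,

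$$|\phi(\mathrm it)|\le Ce^{(C_1\theta-c_1/3)k},\qquad|t|\le\varrho/2.$$

We fix $\theta=c_1/(6C_1)$.

Suppose now that $\varrho/2<|t|\le\pi$, so that $vt^2\ge\theta k/4$. Choose $S\subset B_k\setminus\{0,e_i\}$ with $|S|\ge c|B_k|$ and mutual distances larger than $r$. Given the variables outside $S$, those in $S$ are independent, with variances at least $ce^{-|h|}$. Hence $|\phi(\mathrm it)|\le e^{-cvt^2}\le e^{-c\theta k/4}$.

Fourier inversion now gives $|\pi_h(g\mathbf 1_{\mathcal N=n})|\le Ce^{-ck}$. Divide by $\pi_h(\mathcal N=n)$ and use Lemma 2.1(4). ∎

Call a form *localized* if it is a sum $\kappa=\sum_{k\ge1}\kappa^{(k)}$ of forms, where $\kappa^{(k)}$ vanishes on bonds not contained in $B_k$, depends only on sites of $B_{k+r}$, and is bounded by $Ce^{-ck}$. Call it *local* if the sum is finite. Set $(\tau_x\kappa)_b=\tau_x(\kappa_{b-x})$ and $\bar\kappa=\sum_x\tau_x\kappa\in\mathcal H$. By translation invariance, $\langle\bar\kappa,\omega\rangle_{\mathcal H}=\mu_\infty((\kappa,\omega))$ for $\omega\in\mathcal H$.

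**Lemma 3.2.** *For every $\varepsilon>0$ there are localized forms $\kappa^p$ and local functions $F^p$, both linear in $p\in\mathbb R^d$, such that*

$$\operatorname{div}\kappa^p=\sum_i(Dp)_i(\eta_0-\eta_{e_i}),\qquad\|\bar\kappa^p-\omega^p\|_{\mathcal H}+\|\alpha^p+\nabla\Gamma_{F^p}-\omega^p\|_{\mathcal H}\le\varepsilon|p|.$$

*Proof.* It suffices to treat the vectors $p$ of a basis. The existence of $F^p$ follows from the definition of $\omega^p$.

*Step 1: an exact representation.* Put $g_0=\eta_0-\eta_{e_i}$ and $g_k(\eta)=\nu^\eta_{B_k,\mathcal N_{B_k}(\eta)}(g_0)$ for $k\ge1$. By the tower property, $g_{k-1}-g_k$ has mean zero under every canonical measure on $B_k$.

Let $L_{B_k}$ be the generator restricted to the bonds of $B_k$. Its spectral gap is at least $ck^{-2}$ by Theorem 2.1, and each configuration has canonical probability at least $e^{-Ck^d}$. On mean-zero functions, $e^{tL_{B_k}}$ therefore has supremum-norm operator bound $\min\{1,e^{Ck^d-ct/k^2}\}$. By Lemma 3.1,

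$$U_k=-\int_0^\infty e^{tL_{B_k}}(g_{k-1}-g_k)\,dt$$

is bounded by $Ck^{d+2}e^{-ck}$. It depends only on sites of $B_{k+r}$ and solves $L_{B_k}U_k=g_{k-1}-g_k$. Summing the forms $(\mathbf 1_{b\subset B_k}\nabla_bU_k)_b$ over $k$ gives a localized form $\zeta^i$ with $\operatorname{div}\zeta^i=\eta_0-\eta_{e_i}$.

*Step 2: its inner products.* By (2.2), decay of correlations and translation invariance,

$$\begin{aligned}\langle\bar\zeta^i,\nabla\Gamma_F\rangle_{\mathcal H}&=-\sum_x\operatorname{Cov}_{\mu_\infty}(\eta_0-\eta_{e_i},\tau_xF)=0,\\ \langle\bar\zeta^i,\alpha^q\rangle_{\mathcal H}&=-\sum_x(q\cdot x)\operatorname{Cov}_{\mu_\infty}(\eta_0-\eta_{e_i},\eta_x)=\chi q_i.\end{aligned} \tag{3.3}$$

Also $\langle\omega^p,\alpha^q\rangle_{\mathcal H}=\chi\,q\cdot Dp$ by (2.4). Hence $\omega^p-\sum_i(Dp)_i\bar\zeta^i$ is orthogonal to $\mathcal H_0$ and to every $\alpha^q$. By Theorem 2.2 it is orthogonal to all closed forms.

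*Step 3: adding cycles.* Let $\mathcal Z=\{\bar\kappa:\kappa\text{ local},\ \operatorname{div}\kappa=0\}$. We claim that every $\omega\in\mathcal Z^\perp$ is closed.

Consider a closed path $\xi_0,\dots,\xi_m=\xi_0$ of configurations in a box $\Delta$, using bonds $b_1,\dots,b_m$ at distance more than $r$ from $\Delta^c$. Let $w(\eta)=\exp(-\sum_{A\subset\Delta}J_A\prod_{x\in A}\eta_x)$, and let $g$ be a local function of $\eta_{\Delta^c}$. Define

$$\kappa_b=\frac{g}{c_b\,w}\sum_{j:\,b_j=b}\big(\mathbf 1_{\eta_\Delta=\xi_{j-1}}-\mathbf 1_{\eta_\Delta=\xi_j}\big).$$

Detailed balance shows that $\kappa$ is a form, and its divergence telescopes to zero. By the Gibbs property,

$$0=\langle\bar\kappa,\omega\rangle_{\mathcal H}=\frac1{w(\xi_0)}\,\mu_\infty\Big(g\,\mathbf 1_{\eta_\Delta=\xi_0}\sum_j\omega_{b_j}(\xi_{j-1},\eta_{\Delta^c})\Big).$$

Since $g$ is arbitrary, the claim follows.

By Step 2, $\omega^p-\sum_i(Dp)_i\bar\zeta^i$ lies in $\mathcal Z^{\perp\perp}$, the closure of $\mathcal Z$. We obtain $\kappa^p$ by adding a suitable local divergence-free form to $\sum_i(Dp)_i\zeta^i$. ∎

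We now transfer these objects to $\Lambda_N$.

**Proposition 3.1.** *Let $G_1,\dots,G_\ell\in\operatorname{Dom}\mathcal A$ and $\varepsilon>0$. There are functions $\hat Y_j$, forms $K_j$ on $\Lambda_N$, and a typical set $\mathcal G$ such that:*

1. *$|K_{j,b}|+|\nabla_b\hat Y_j|\le CN^{-1-d/2}$ everywhere;*
2. *$\hat Y_j-Y(G_j)$ and $N^2\operatorname{div}K_j+Y(\mathcal AG_j)$ are $\varepsilon$-small;*
3. *on $\mathcal G$, $\ N^2|\nabla\hat Y_j-K_j|^2\le\varepsilon$ and $|N^2(K_i,K_j)-\langle G_i,\mathcal AG_j\rangle_{L^2}|\le\varepsilon$.*

*Proof.* Fix $\varepsilon'\in(0,1)$ and take $\kappa^p,F^p$ from Lemma 3.2 with accuracy $\varepsilon'$.

The vector field $D\nabla G_j$ has divergence $-\mathcal AG_j\in L^2$ and zero normal trace. Smooth compactly supported fields are dense among such fields in the norm of $H(\operatorname{div})$ [12, Chapter I, §2.2]. We can therefore choose $W_j\in C_c^\infty((0,1)^d;\mathbb R^d)$ and $\tilde G_j\in C^\infty([0,1]^d)$ with

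$$\|\tilde G_j-G_j\|_{H^1}+\|W_j-\nabla G_j\|_{L^2}+\|\nabla\cdot DW_j+\mathcal AG_j\|_{L^2}\le\varepsilon'.$$

Let $\kappa^p_N$ be the part of $\kappa^p$ with $k\le\sqrt N$, and let $\beta_N=N^{-1}(\chi N^d)^{-1/2}$. Define

$$K_j=\beta_N\sum_x\tau_x\kappa_N^{W_j(x/N)},\qquad\hat Y_j=Y(\tilde G_j)+\beta_N\sum_x\Big[\tau_xF^{W_j(x/N)}-\mu\big(\tau_xF^{W_j(x/N)}\big)\Big].$$

Since $W_j$ has compact support, only bonds inside $\Lambda_N$ occur. For $b=\{y,y+e_i\}$, smoothness and localization give, uniformly in $\eta$,

$$\begin{aligned}K_{j,b}&=\beta_N\big[\bar\kappa_b^{W_j(y/N)}+O(N^{-1})\big],\\ \nabla_b\hat Y_j&=\beta_N\big[\alpha_b^{\nabla\tilde G_j(y/N)}+\nabla_b\Gamma_{F^{W_j(y/N)}}+O(N^{-1})\big].\end{aligned} \tag{3.4}$$

This proves (1).

By Lemma 2.1(3), the second term of $\hat Y_j$ is $O(N^{-2})$-small. Summation by parts gives

$$N^2\operatorname{div}K_j=Y(u^N)+o(1)$$

uniformly in $\eta$, where the step function $u^N$ is the discrete divergence of $DW_j$. Here the truncation of $\kappa^p$ costs $O(N^Ce^{-c\sqrt N})$. The centering costs $O(N^Ce^{-cN})$, because $\sum_xu^N_x=0$ and $\mu(\eta_x)$ is constant up to $Ce^{-cN}$ on the support of $u^N$. Since $u^N\to\nabla\cdot DW_j$ in $L^2$, (3.1) proves (2) for small $\varepsilon'$.

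By (3.4), the functions $N^2|\nabla\hat Y_j-K_j|^2$ and $N^2(K_i,K_j)$ are, up to $o(1)$, finite sums of averages $N^{-d}\sum_yw(y/N)\tau_yg$. Here $w$ is continuous and $g$ is a uniform limit of local functions. By Lemma 2.1(3) and (2.1), such an average is as close as we wish to $\mu_\infty(g)\int w$ on a typical set. The resulting limits are

$$\frac1\chi\int\big\|\alpha^{\nabla\tilde G_j}+\nabla\Gamma_{F^{W_j}}-\bar\kappa^{W_j}\big\|_{\mathcal H}^2=O(\varepsilon'^2)$$

and

$$\frac1\chi\int\langle\bar\kappa^{W_i},\bar\kappa^{W_j}\rangle_{\mathcal H}=\int\nabla G_i\cdot D\nabla G_j+O(\varepsilon').$$

The implied constants depend only on the model and the $G_j$. This proves (3). ∎

### 3.3. Reduction of the entropy to finitely many modes

Divide $(0,1)^d$ into $M^d$ equal cubes $Q$, and put $\psi_Q=M^{d/2}\mathbf 1_Q$. The next result is a two-scale decomposition in the spirit of [15]. The averaging over positions of the cuts is related to the one in [5, 3]. We need the sharp coefficient $1/2$ and no surface error.

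**Proposition 3.2.** *For every $\varepsilon>0$ there are $M$, $C$ and a typical set $\mathcal G$ such that every density $f$ supported in $\mathcal G$ satisfies*

$$\operatorname{Ent}f\le\Big(\frac12+\varepsilon\Big)\sum_Q\nu\big(fY(\psi_Q)^2\big)+\varepsilon I(f)+C\log N.$$

*Proof.* For $\Delta\subset\Lambda_N$, let $\mathsf H(\Delta)$ be the relative entropy of the $\Delta$-marginal of $f\nu$ with respect to that of $\mu$. It increases with $\Delta$. Write $\mathsf H=\mathsf H(\Lambda_N)$. By (2.1) and Theorem 2.1,

$$\operatorname{Ent}f\le\mathsf H\le C\bar I(f).$$

*Step 1: walls of small entropy.* Let $M\ge2$ and $w=\lceil\log^2N\rceil$. For $1\le i\le d$ and $1\le s\le w$, set

$$\mathcal W_{i,s}=\big\{x\in\Lambda_N:\ 1\le x_i-\lfloor jN/M\rfloor-2sw\le r\text{ for some }1\le j<M\big\}.$$

For fixed $i$, these sets are at mutual distance at least $w$. Condition $\mu$ on the variables in any set $\Delta$. By Lemma 2.1(2), the joint law on the sets $\mathcal W_{i,s}\setminus\Delta$, $s\le w$, is at most twice the product of its marginals. Relative entropy with respect to a product measure is superadditive, so the chain rule gives

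$$\sum_{s=1}^w\big[\mathsf H(\Delta\cup\mathcal W_{i,s})-\mathsf H(\Delta)\big]\le\mathsf H+1.$$

Choose the best $s$ successively for $i=1,\dots,d$, each time letting $\Delta$ be the union of the walls already chosen. The final union $\mathcal W$ satisfies $\mathsf H(\mathcal W)\le d(\mathsf H+1)/w=o(1)\bar I(f)$.

The complement of $\mathcal W$ consists of $M^d$ boxes $B_Q^\circ$, which are independent under $\mu$ given $\eta_{\mathcal W}$. Each lies in a cube $B_Q\subset\Lambda_N$ of side $\lceil N/M\rceil+3w^2$ that does not depend on the chosen shifts. Tensorization of entropy and monotonicity of $\mathsf H(\cdot)$ give

$$\mathsf H-\mathsf H(\mathcal W)\le\sum_Q\big[\mathsf H-\mathsf H(\Lambda_N\setminus B^\circ_Q)\big]\le\sum_Q\big[\mathsf H-\mathsf H(\Lambda_N\setminus B_Q)\big]. \tag{3.5}$$

*Step 2: one cube.* Let $B=B_Q$, and let $\pi^\eta$ be $\mu$ conditioned on $\eta_{B^c}$. On $\Omega_N$ the variables outside $B$ determine $\mathcal N_B$. Conditioning $\pi^\eta$ on this number and applying Theorem 2.1, we get

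$$\mathsf H-\mathsf H(\Lambda_N\setminus B)\le\frac{CN^2}{M^2}\sum_{b\subset B}\nu\big(c_b(\nabla_b\sqrt f)^2\big)-\nu\Big(f\log\pi^\eta\big(\mathcal N_B=\mathcal N_B(\eta)\big)\Big), \tag{3.6}$$

with $C$ independent of $M$. A bond lies in at most $2^d$ of the cubes. We fix $M$ so large that the first terms on the right sum to at most $\varepsilon I(f)/2$.

Take $\delta$ from Lemma 2.2, and let $\mathcal G$ be the set where $|\mathcal N_{B_Q}-\rho|B_Q||\le\delta|B_Q|$ for all $Q$. It is typical by Lemma 2.1(3) and (2.1). The last term in (3.6), with its sign, is then at most

$$\frac{1+\varepsilon}2\,\nu(fZ_Q^2)+d\log N,\qquad Z_Q=\frac{\mathcal N_B-\pi^\eta(\mathcal N_B)}{\sqrt{\chi|B|}}.$$

*Step 3: recentering.* We check that $Z_Q-Y(\psi_Q)$ is $\varepsilon'$-small for every $\varepsilon'>0$. If $\pi^\eta(\mathcal N_B)$ is replaced by $\mu(\mathcal N_B)$, this follows from (3.1).

It remains to consider $|B|^{-1/2}\sum_{x\in B}[\pi^\eta(\eta_x)-\mu(\eta_x)]$. By mixing, the sites at distance more than $w$ from $B^c$ contribute $o(1)$ uniformly. The other $O(wN^{d-1})$ sites contribute the conditional expectation of a centered linear statistic. By Jensen's inequality and Lemma 2.1(3), this contribution is $O(w/N)$-small.

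Thus (3.2) gives $\frac{1+\varepsilon}2\nu(fZ_Q^2)\le(\frac12+\varepsilon)\nu(fY(\psi_Q)^2)+o(1)\bar I(f)$. Combining this with (3.5) and (3.6) finishes the proof. ∎

### 3.4. Proof of Theorem 3.2

Fix $\varepsilon\in(0,1/2)$ and take $M$ from Proposition 3.2. Complete $\varphi_0,\dots,\varphi_{k_0}$ by $u_1,\dots,u_\ell$ to an orthonormal basis of the span of these eigenfunctions and the $\psi_Q$. Since $Y$ is linear and $Y(\varphi_0)=0$, Bessel's inequality gives

$$\sum_QY(\psi_Q)^2\le|\mathbf Y|^2+\sum_{j=1}^\ell Y(u_j)^2.$$

Write $\bar a=a_{k_0+1}$. We shall prove that, for densities supported in a suitable typical set,

$$\sum_j\nu\big(fY(u_j)^2\big)\le\Big(\frac4{\bar a}+\varepsilon\Big)\bar I(f). \tag{3.7}$$

The theorem then follows from Proposition 3.2, because $(\frac12+\varepsilon)(4/\bar a+\varepsilon)+\varepsilon\le2/a$ for small $\varepsilon$.

Apply Proposition 3.1 to $G_j=-\mathcal A^{-1}u_j$ with accuracy $\varepsilon'\in(0,1)$. The matrix $\langle G_i,\mathcal AG_j\rangle=\langle u_i,\mathcal A^{-1}u_j\rangle$ has norm at most $1/\bar a$. On the corresponding typical set, therefore,

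$$N^2\Big|\sum_jz_jK_j\Big|^2\le(\bar a^{-1}+\ell\varepsilon')|z|^2\qquad\text{for all }z\in\mathbb R^\ell. \tag{3.8}$$

Choose smooth $\tilde u_j$ so close to $u_j$ that $Z_j=Y(\tilde u_j)$ differs from $Y(u_j)$ by an $\varepsilon'$-small function. Then $X_j=Z_j-N^2\operatorname{div}K_j$ is $4\varepsilon'$-small, and $|\nabla_bZ_j|\le CN^{-1-d/2}$. Define

$$\Theta_b=\sum_j\big(Z_j+\tfrac12\nabla_bZ_j\big)K_{j,b}.$$

The factor in parentheses is invariant under the exchange on $b$, so $\Theta$ is a form. By Proposition 3.1(1) and (3.8),

$$|Z|^2=N^2\operatorname{div}\Theta+Z\cdot X+O(1),\qquad N|\Theta|\le(\bar a^{-1}+\ell\varepsilon')^{1/2}|Z|+1,$$

where the second bound holds on the typical set. Put $m=\nu(f|Z|^2)^{1/2}$. Integrating against $f$ and using (2.3) and (3.2), we obtain

$$m^2\le\big(2\bar a^{-1/2}+C_\ell\sqrt{\varepsilon'}\big)\bar I(f)^{1/2}m+2\bar I(f)^{1/2}+C,$$

with $C_\ell$ independent of $\varepsilon'$. Since $\bar I(f)\ge\log N\to\infty$, it follows that

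$$m\le\big(2\bar a^{-1/2}+C_\ell\sqrt{\varepsilon'}+o(1)\big)\bar I(f)^{1/2}.$$

By (3.2), replacing $Z_j$ by $Y(u_j)$ only changes $C_\ell$. Taking $\varepsilon'$ small proves (3.7). ∎

### 3.5. Proof of Theorem 3.3

The total jump rate is at most $CN^{d+2}$. Counting jumps in the stationary process, whose law we denote by $\mathbb P_\nu$, gives for every $\mathcal B\subset\Omega_N$

$$\mathbb P_\nu\big(\eta(t)\in\mathcal B\text{ for some }t\le T\big)\le(1+CTN^{d+2})\,\nu(\mathcal B). \tag{3.9}$$

By Cauchy–Schwarz, every event $E$ satisfies

$$\mathbb P_f(E)\le\|f\|_2\,\mathbb P_\nu(E)^{1/2}. \tag{3.10}$$

Apply Proposition 3.1 to $\varphi_1,\dots,\varphi_{k_0}$, with an accuracy $\varepsilon$ to be chosen. Fix one of these eigenfunctions $\varphi$, drop the index, and write $Y=Y(\varphi)$. Set

$$V=N^2L_N\hat Y+a_1Y=N^2\operatorname{div}(\nabla\hat Y-K)+\big[N^2\operatorname{div}K+Y(\mathcal A\varphi)\big].$$

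Let $\mathsf M$ be the Dynkin martingale of $\hat Y$. With subscripts denoting evaluation along the process,

$$Y_t-Y_0+a_1\int_0^tY_u\,du=\mathsf M_t+\int_0^tV_u\,du+(Y-\hat Y)_t-(Y-\hat Y)_0. \tag{3.11}$$

Put $z=\gamma R/(10\sqrt{k_0})$. If the right side of (3.11) stays within $5z$ of zero on $[0,s]$, variation of constants gives $|Y_t-e^{-a_1t}Y_0|\le10z$ there. It suffices to ensure this for each of the $k_0$ components.

By (2.3), (3.2) and Proposition 3.1, every density $g$ supported in $\mathcal G$ satisfies $|\nu(gV)|^2\le C_1\varepsilon\bar I(g)$, with $C_1$ independent of $\varepsilon$. Hence, for real $\theta$,

$$\theta\,\nu(gV)-I(g)\le C_1\varepsilon\theta^2/4+\log N.$$

The supremum of the left side over such $g$ is the top eigenvalue of $N^2L_N+\theta V$ with killing outside $\mathcal G$. The Feynman–Kac formula and Chebyshev's inequality thus give, for $t\le s$,

$$\mathbb P_\nu\Big(\Big|\int_0^tV_u\,du\Big|>z,\ \ \eta(u)\in\mathcal G\text{ for all }u\le s\Big)\le2N^se^{-z^2/(C_1\varepsilon s)}.$$

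We apply this on a time grid of mesh $N^{-d-2}$. Since $|V|\le CN^{1+d/2}$, the integral varies by $o(1)$ between grid points.

Let $E$ be the event that at some $t\le s$ we have $\eta(t)\notin\mathcal G$, or $|\int_0^tV_u\,du|>2z$, or $|Y-\hat Y|_t>z$. By the last bound, (3.2) and (3.9),

$$\mathbb P_\nu(E)\le N^C\big(e^{-c_0N^d}+e^{-z^2/(C_1\varepsilon s)}+e^{-z^2/\varepsilon}\big),$$

where $c_0>0$ depends on $\varepsilon$. Choose $\varepsilon$ so that the last two exponents are at least $(2A+3)R^2$ in absolute value. Then choose $\delta\le1$ with $(2A+3)\delta^2\le c_0$. Since $R\ge\log N$, (3.10) gives $\mathbb P_f(E)\le e^{-R^2}$.

Finally, Proposition 3.1(1) implies

$$N^2\big(e^{-\theta\hat Y}L_Ne^{\theta\hat Y}-\theta L_N\hat Y\big)\le C\theta^2\qquad\text{for }|\theta|\le N^{1+d/2}.$$

Thus $\exp(\theta\mathsf M_t-C\theta^2t)$ is a supermartingale from every starting point, and $\mathbb P_f(\sup_{t\le s}|\mathsf M_t|>z)\le2e^{-cR^2}$. Summing over the components and decreasing $\delta$ proves the theorem. ∎

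## 4. Analysis of the mixing time

For $U\subset\Omega_N$, let $S^U_t$ be the semigroup of the process killed outside $U$. By reversibility, $S^U_tf$ is the density at time $t$ of the surviving part of $\mathbb P_f$. The following is Gross's hypercontractivity argument [14, 7] with a defect term. Its proof is in Appendix A.3.

**Lemma 4.1.** *Let $a>0$ and $m\ge0$. Suppose that $\operatorname{Ent}g\le\frac2aI(g)+m$ for all densities $g$ supported in $U$. If $q\in\{2,3\}$, $e^{2at}\ge2$, $f\ge0$ and $\nu(f)\le1$, then*

$$\log^+\|S^U_tf\|_q\le4e^{-2at}\log^+\|f\|_2+m.$$

By Theorem 2.1, the lemma applies with $U=\Omega_N$, $m=0$ and some $a=a_*>0$ independent of $N$.

### 4.1. Proof of the upper bound in Theorem 3.1

Fix $0<a<a_1$. Let $\mathcal G$ be given by Theorem 3.2 with $k_0=0$, and let $\nu(\mathcal G^c)\le e^{-c_0N^d}$. Write $f_t=f^\xi_t$. All estimates below are uniform in $\xi$.

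*Entering the moderate window.* We have $\log\|f_0\|_2\le CN^d$. By Lemma 4.1 with $U=\Omega_N$, there is $t_0$ independent of $N$ such that $\|f_{t_0}\|_3\le e^{c_0N^d/16}$.

*Crossing the window.* Fix $s$ with $4e^{-2as}\le1/2$. Applying Lemma 4.1 $n$ times, with $U=\mathcal G$ and $m=C\log N$, gives

$$\log^+\|S^{\mathcal G}_{ns}f_{t_0}\|_2\le C(4e^{-2as})^nN^d+C\log N.$$

Let $T$ be the least multiple of $s$ exceeding $d\log N/(2a-s^{-1}\log4)$. Then $\|S_T^{\mathcal G}f_{t_0}\|_2\le N^C$.

Consider the killed part $g=f_{t_0+T}-S^{\mathcal G}_Tf_{t_0}$. Since $0\le g\le f_{t_0+T}$, we have $\|g\|_3\le e^{c_0N^d/16}$. By (3.9), the stationary process leaves $\mathcal G$ before time $T$ with probability at most $e^{-c_0N^d/2}$. So (3.10) gives $\|g\|_1\le e^{-3c_0N^d/16}$. It follows that $\|g\|_2^4\le\|g\|_1\|g\|_3^3\le1$, and hence $\log\|f_{t_0+T}\|_2\le C\log N$.

*Reaching equilibrium.* Apply Lemma 4.1 with $U=\Omega_N$ for a further time $t_1=a_*^{-1}\log\log N$. This gives $\log\|f_{t_0+T+t_1}\|_2\le C/\log N$.

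The quantity $\|f_t-1\|_2^2=\|f_t\|_2^2-1$ is nonincreasing in $t$. For $a$ close to $a_1$ and $s$ large we have $t_0+T+t_1\le(1+\varepsilon)t_N$, which proves the upper bound. ∎

### 4.2. Proof of the lower bound in Theorem 3.1

As in Wilson's method [24], the distinguishing statistic is the slowest mode. Let $k_0$ be the multiplicity of $a_1$, fix $a\in(a_1,a_{k_0+1})$, and take $\mathcal G$ from Theorem 3.2. Fix $s$ so large that

$$e^{-a_1s}\le\tfrac12,\qquad64\,e^{-2(a-a_1)s}\le\tfrac12.$$

Put $\gamma=e^{-a_1s}/2$ and $A=400e^{2a_1s}$. Take $\delta$ from Theorem 3.3, noting that it may be decreased, and set $R_0=\delta N^{d/2}$.

*Step 1: the initial law.* We claim that, for small $\delta$,

$$\nu(R_0\le|\mathbf Y|<2R_0)\ge e^{-3R_0^2}. \tag{4.1}$$

Let $\Pi$ denote averaging over the cubes $Q$ of side $1/M$. Choose lattice cubes $B_Q\subset NQ$ of side $N/M-O(1)$, at mutual distances larger than $r$. Condition $\mu$ on the remaining $O(N^{d-1})$ sites. Since $\int\varphi_1=0$, for each such conditioning we can choose integers

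$$m_Q=\big(\rho+\tfrac32\delta\sqrt\chi\;\Pi\varphi_1|_Q\big)|B_Q|+o(N^d)$$

that bring the total number of particles to exactly $n_N$.

The cubes are conditionally independent. As $\varphi_1$ is bounded, Lemma 2.2 with $\varepsilon=1$ applies for small $\delta$, whatever $M$ is. The event that $\mathcal N_{B_Q}=m_Q$ for all $Q$ therefore has $\mu$-probability at least $\exp(-\frac94R_0^2-o(N^d))$. It is contained in $\Omega_N$, so its $\nu$-probability is no smaller.

On this event $Y(\Pi\varphi_k)=\frac32R_0\langle\Pi\varphi_1,\Pi\varphi_k\rangle+o(R_0)$. Moreover, we always have

$$|Y(\varphi_k-\Pi\varphi_k)|\le\chi^{-1/2}N^{d/2}\|\varphi_k-\Pi\varphi_k\|_{L^2}.$$

Taking $M$ large proves (4.1). We start the process from $\nu$ conditioned on the event in (4.1).

*Step 2: successful intervals.* The *label* of a configuration with $0<|\mathbf Y|<2R_0$ is the number $R\in\{2^{-j}R_0:j\ge0\}$ with $R\le|\mathbf Y|<2R$. Call an interval $[ns,(n+1)s]$ with initial label $R$ *successful* if the process stays in $\mathcal G$ during it and

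$$\sup_{t\le s}|\mathbf Y_{ns+t}-e^{-a_1t}\mathbf Y_{ns}|\le\gamma R.$$

During such an interval the process stays in $U_R=\mathcal G\cap\{|\mathbf Y|\le3R\}$. At its end $\gamma R\le|\mathbf Y|<2R$, so the new label $R'$ satisfies

$$\tfrac14e^{-a_1s}R\le R'\le R. \tag{4.2}$$

Let $n_*$ be the largest $n$ with $(e^{-a_1s}/4)^nR_0\ge\log N$. After at most $n_*$ successful intervals the label is at least $\log N$, and there are $O(\log N)$ such labels.

*Step 3: propagating the density bound.* Let $f_{n,R}$ be the density of $\eta(ns)$ restricted to the event that the first $n$ intervals are successful and the current label is $R$. We show by induction that

$$\|f_{n,R}\|_2\le e^{AR^2}\qquad\text{for }n\le n_*. \tag{4.3}$$

For $n=0$ this follows from (4.1). By the Markov property, $f_{n+1,R'}\le\sum_RS_s^{U_R}f_{n,R}$, where the sum is over labels satisfying (4.2).

By Theorem 3.2, Lemma 4.1 applies on $U_R$ with $m=9R^2+C\log N\le10R^2$. Since $R^2\le16e^{2a_1s}R'^2$,

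$$\log^+\|S_s^{U_R}f_{n,R}\|_2\le(4e^{-2as}A+10)R^2\le\big(\tfrac12A+160e^{2a_1s}\big)R'^2=\tfrac9{10}AR'^2.$$

Summing over $R$ adds $O(\log\log N)\le AR'^2/10$ to the logarithm. This proves (4.3).

*Step 4: conclusion.* By (4.3), Theorem 3.3 applies to each $f_{n,R}$. If $\delta$ is small enough, (3.9) and (3.10) also bound by $e^{-cN^d}$ the mass of $f_{n,R}$ that leaves $\mathcal G$ within time $s$. So the probability that one of the first $n_*$ intervals fails is at most

$$C\log^2N\,\big(e^{-\delta\log^2N}+e^{-cN^d}\big)\to0.$$

Hence $|\mathbf Y_{n_*s}|\ge\log N$ with probability tending to one. On the other hand, $\nu(|\mathbf Y|\ge\log N)\to0$ by (3.1) and (3.2). The total variation distance from $\nu$ thus tends to one at time

$$n_*s=(1+o(1))\frac{d\log N}{2(a_1+s^{-1}\log4)}.$$

By convexity the same holds for the worst deterministic starting point, and by monotonicity it holds at all earlier times. For $s$ large we have $n_*s\ge(1-\varepsilon)t_N$. This completes the proof of Theorem 3.1. ∎

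## 5. The case of the Ising model

Put $s_x=2\eta_x-1$ and consider the nearest-neighbor energy $-\beta\sum s_xs_y$. Let $\beta_c(d)$ be the critical inverse temperature, with $\beta_c(1)=\infty$. Take rates that satisfy Hypothesis 2 and are invariant under the symmetries of the lattice, such as the Metropolis or heat-bath rates.

**Corollary 5.1.** *Let $d\ge1$, $0\le\beta<\beta_c(d)$ and $0<\rho<1$. Then the matrix $D$ is a positive scalar $D(\beta,\rho)$. For arbitrary boundary conditions and every $\theta\in(0,1)$,*

$$T_N(\theta)=(1+o(1))\frac{d\,N^2\log N}{2\pi^2D(\beta,\rho)}.$$

*Proof.* We check Hypothesis 1(b). Ding, Song and Sun [8] proved that, for a ferromagnetic Ising model on a finite graph with arbitrary external fields,

$$\mathbb E[s_x\mid s_y=1]-\mathbb E[s_x\mid s_y=-1]$$

is at most its value in zero field. Apply this on $\Lambda\cup\{y\}$, absorbing the other boundary spins into the fields. The zero-field value is twice the two-point function. By Griffiths' inequality and the sharpness theorem [1], it is at most $Ce^{-c|x-y|}$ when $\beta<\beta_c$. A monotone coupling and a sum over $x\in\Delta$ give Hypothesis 1(b).

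Formula (2.4) is invariant under the lattice symmetries, so $D$ is scalar and $a_1=\pi^2D$. Theorem 3.1 now applies. ∎

For $\beta=0$ and $c_b\equiv1$ we have $D=1$. In $d=1$ this gives the value $N^2\log N/(2\pi^2)$ of [24, 16].

Theorem 3.1 does not require ferromagnetism. Hypothesis 1(b) holds for every sufficiently weak finite-range interaction, by Dobrushin's condition. It also holds for every finite-range interaction in $d=1$, by contraction of the transfer matrices.

## 6. Conclusions and Future Work

We have shown that the mixing time of a strongly mixing lattice gas is determined, to leading order, by the linearization of its hydrodynamic equation at equilibrium. In the upper bound, the nonlinear initial stage takes $O(N^2)$ units of the original time and the final stage $O(N^2\log\log N)$. The rest is spent in the moderate deviation regime.

We have not determined the cutoff window or the limiting profile. One expects a window of order $N^2$ and a Gaussian profile, and a proof would probably require a quantitative version of Lemma 3.2. We have also not treated periodic boundary conditions, densities tending to $0$ or $1$, or the critical temperature.

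## Appendix A

### A.1. Proof of Lemma 2.1

These estimates are standard; see [9, 2] for related statements. Put $v=e^{-|h|}|\Lambda|$. Fix $S\subset\Lambda$ with $|S|\ge c|\Lambda|$ and mutual distances larger than $r$. Given the variables outside $S$, the number $\mathcal N_S$ is a sum of independent Bernoulli variables, with total variance between $cv$ and $Cv$.

(1) The lower bound follows from this conditioning. For the upper bound, Hypothesis 1(b) gives

$$|\operatorname{Cov}_\pi(\eta_x,\eta_y)|=\operatorname{Var}_\pi(\eta_y)\,\big|\pi(\eta_x\mid\eta_y=1)-\pi(\eta_x\mid\eta_y=0)\big|\le Ce^{-|h|}e^{-c|x-y|}.$$

(2) Let $\pi'$ be $\pi$ conditioned on $\eta_{\Delta'}$. Flipping one variable $\eta_y$, $y\in\Delta'$, multiplies $\pi'(\eta_\Delta)$ by $\pi'(w\mid\eta_\Delta)/\pi'(w)$. Here $w$ depends on the sites within distance $r$ of $y$ and is bounded above and below. Changing $\eta_\Delta$ one site at a time in Hypothesis 1(b) bounds this ratio by $1+C|\Delta|e^{-ck}$. Any two values of $\eta_{\Delta'}$ differ by at most $|\Delta'|$ flips, and the claim follows.

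(3) Reveal the sites of $\Lambda$ one by one. By Hypothesis 1(b), revealing $y$ changes the conditional expectation of the sum by at most $C_g\sum_x|w_x|e^{-c|x-y|}$. The squares of these bounds add up to at most $C_g\sum_xw_x^2$. Apply the Azuma–Hoeffding bound for exponential moments.

(4) A sum of independent Bernoulli variables with variance $v'$ has point probabilities within $C/v'$ of the corresponding Gaussian density (see [20]). By (1) and Chebyshev's inequality, with probability at least $1/2$ the conditional mean of $\mathcal N_\Lambda$ given $\eta_{S^c}$ is within $C\sqrt v$ of $n$. Hence $\pi(\mathcal N_\Lambda=n)\ge cv^{-1/2}$ whenever $v$ exceeds a constant $v_0$.

Suppose that $v\le v_0$. Exchanging particles and holes if necessary, assume $h\le0$. Then $1\le n\le Cv$, and $\pi(\mathcal N_\Lambda=0)\ge(1+Ce^h)^{-|\Lambda|}\ge e^{-Cv}$. Therefore

$$\pi(\mathcal N_\Lambda=n)\ge e^{-Cv}\binom{|\Lambda|}n(ce^h)^n\ge e^{-Cv}(cv/n)^n\ge c.\qquad∎$$

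### A.2. Proof of Lemma 2.2

Let $\Psi(t)=\log\pi(e^{t\mathcal N_B})$ and choose $t$ with $\Psi'(t)=n$. For large $B$ we have $|n-\Psi'(0)|\le C\delta|B|$, so $|t|\le C\delta$ by Lemma 2.1(1). For small $\delta$, continuity of $\chi(\cdot)$ then gives $\Psi''\ge\chi|B|/(1+\varepsilon)$ between $0$ and $t$. Consequently

$$tn-\Psi(t)\le t\big(n-\Psi'(0)\big)-\frac{\chi|B|t^2}{2(1+\varepsilon)}\le(1+\varepsilon)\frac{(n-\Psi'(0))^2}{2\chi|B|}.$$

Since $\pi(\mathcal N_B=n)=e^{\Psi(t)-tn}\,\mu^\sigma_{B,h+t}(\mathcal N_B=n)$, Lemma 2.1(4) completes the proof. ∎

### A.3. Proof of Lemma 4.1

We may assume that $f$ is nonzero and supported in $U$. For $0\le u\le t$, set

$$f_u=S^U_uf,\qquad p=p(u)=1+(q-1)e^{2a(u-t)},\qquad g=f_u^p/\nu(f_u^p).$$

Then $g$ is a density supported in $U$. Differentiate, and use the elementary inequality $(x-y)(x^{p-1}-y^{p-1})\ge4(p-1)p^{-2}(x^{p/2}-y^{p/2})^2$ for $x,y\ge0$. Since $p'=2a(p-1)$,

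$$\frac d{du}\log\|f_u\|_p\le\frac{p'}{p^2}\operatorname{Ent}g-\frac{4(p-1)}{p^2}I(g)\le\frac{p'}{p^2}\,m.$$

Integration gives $\log\|f_t\|_q\le\log\|f\|_{p(0)}+m$, where $1<p(0)\le2$. By interpolation,

$$\|f\|_{p(0)}\le\|f\|_1^{1-\theta}\|f\|_2^\theta,\qquad\theta=\frac{2(p(0)-1)}{p(0)}\le4e^{-2at}.$$

As $\|f\|_1\le1$, the lemma follows. ∎
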